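\documentclass[a4paper]{article}
\usepackage{amsthm,amsmath,amssymb}
\newtheorem{teor}{Theorem}[section]
\newtheorem{lemm}[teor]{Lemma}
\newtheorem{defi}[teor]{Definition}
\theoremstyle{definition}
\newtheorem{osse}[teor]{Remark}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\eps}{\varepsilon}
\newcommand{\io}{\int_\Omega}
\newcommand{\iga}{\int_\Gamma}
\newcommand{\dn}{\partial_{\boldsymbol n}}
\newcommand{\ddt}{\frac{\mathrm d}{\mathrm dt}}
\newcommand{\av}[1]{\langle{#1}\rangle}
\newcommand{\one}{\mathbf 1}
\newcommand{\calE}{\mathcal E}
\newcommand{\calV}{\mathcal V}
\newcommand{\calR}{\mathcal R}
\newcommand{\calD}{\mathcal D}
\newcommand{\calF}{\mathcal F}
\newcommand{\calC}{\mathcal C}
\newcommand{\exc}{\mathsf e}
\newcommand{\runin}[1]{\smallskip\noindent{\bf #1}~~}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\sign}{sign}
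\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\artanh}{artanh}
\numberwithin{equation}{section}

\begin{document}

\title{Bulk and surface diffusion in the sharp interface limit\\
of the Cahn-Hilliard-de Gennes equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Cahn-Hilliard equation with degenerate mobility and Flory-Huggins potential in two and three dimensions. The gradient coefficient is either constant or has the singular form proposed by de Gennes for polymer blends, and the temperature may depend on the interface width $\eps$. We prove that weak solutions converge to the Mullins-Sekerka flow when the mutual solubility of the components is much larger than $\eps$. When the solubility is of order $\eps$, they converge to a flow driven by bulk and surface diffusion together. Convergence holds as long as the limit interface stays smooth and away from the boundary, and it requires only the convergence of the initial data and of their energies. For general data of bounded energy, subsequences converge globally in time to weak solutions of the limit problem.
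\end{abstract}

\noindent{\bf Key words:}~~Cahn-Hilliard-de Gennes equation, degenerate mobility, sharp interface limit, Mullins-Sekerka flow, surface diffusion, weak-strong uniqueness.

\vspace{2mm}

\noindent{\bf AMS (MOS) subject classification:}~~35K65, 35B25, 35R37, 53E40, 82D60.

\section{Introduction}

We are concerned with the behavior, as $\eps\searrow0$, of the solutions to
\begin{align}
 &u_t-\dive\big(M(u)\nabla\mu\big)=0,\label{CH1}\\
 &\mu=-\eps a(u)\Delta u-\eps\frac{a'(u)}2|\nabla u|^2+\frac1\eps W'(u)\label{CH2}
\end{align}
in $Q=(0,T)\times\Omega$, where $\Omega\subset\RR^n$, $n\in\{2,3\}$, is a smooth bounded domain. We prescribe
\begin{equation}\label{bc}
 u|_{t=0}=u^0_\eps,\qquad \dn u=M(u)\dn\mu=0\quad\text{on }\partial\Omega,
\end{equation}
and we call \eqref{CH1}-\eqref{bc} Problem~(P). The potential is
\begin{equation}\label{W}
 W(u)=W_\theta(u)=\frac\theta2\big[(1+u)\log(1+u)+(1-u)\log(1-u)\big]-\frac{u^2}2+c_\theta,
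\end{equation}
where $\theta\in(0,1)$ and $c_\theta$ is chosen so that $\min W=0$. The minimum is attained at two points $\pm u_\theta$. The remaining coefficients are
\begin{equation}\label{aM}
 a(u)=(1-u^2)^{-\nu},\quad\nu\in\{0,1\},\qquad
 M(u)=\frac{1-u^2}{\beta},\quad \beta:=1-u_\theta^2 .
\end{equation}

For $\nu=1$ this is de Gennes' model \cite{dG} of a symmetric polymer blend, and for $\nu=0$ it is the Cahn-Hilliard equation with concentration dependent mobility. The unknown $u\in[-1,1]$ is the difference of the two volume fractions and $\theta$ is a reduced temperature. The number $\beta$ measures the solubility of each component in the phase rich in the other, and $\beta\sim4e^{-2/\theta}$ as $\theta\searrow0$. Dividing by $\beta$ in \eqref{aM} only fixes the unit of time.

After the mixture has separated, its domains can exchange mass in two ways. Molecules may cross the bulk phases, where $M\approx1$. They may also travel inside the interfaces, which have thickness of order $\eps$ and mobility of order $1/\beta$. The competition between these mechanisms underlies the change of the coarsening law from $t^{1/3}$ to $t^{1/4}$ in deep quenches (see \cite{PBL,KO}). Their relative strength is $\eps/\beta$. We therefore let $\theta$ depend on $\eps$ and assume
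\begin{equation}\label{regime}
 \theta\to\theta_*\in[0,1),\qquad \eps/\beta\to\alpha\in[0,\infty).
\end{equation}
Every fixed temperature $\theta\in(0,1)$ gives $\alpha=0$. The crossover $\alpha>0$ takes place at $2/\theta=\log(4\alpha/\eps)+o(1)$. We shall prove that in the limit the interface $\Gamma(t)$ solves
\begin{align}
 &\Delta h=0\ \text{ in }\Omega\setminus\Gamma,\qquad \dn h=0\ \text{ on }\partial\Omega,\qquad
   u_*h=\sigma H\ \text{ on }\Gamma,\label{S1}\\
 &2u_*V=[\partial_Nh]+2\alpha\sigma\,\Delta_\Gamma h\ \text{ on }\Gamma,\label{S2}
\end{align}
which we call Problem~(S). Here $V$ is the normal velocity, $H$ the mean curvature, $[\partial_Nh]$ the jump of the normal derivative, and
\[
 u_*=\lim u_\theta,\qquad \sigma=\int_0^{u_*}\big(2aW_{\theta_*}\big)^{1/2}.
\]
For $\alpha=0$ this is the Mullins-Sekerka flow. For $\alpha>0$ it contains surface diffusion as well.

The analysis of de Gennes' model has so far concentrated on solvability. Schimperna and Paw\l ow \cite{SP} proved well-posedness and separation from the pure phases for constant mobility, as a first step towards the degenerate system. Canc\`es and Matthes \cite{CM} constructed weak solutions to a nonlocal variant. Existence of weak solutions to (P) with $\nu=1$ was recently proved by Conti, Giorgini and Ricchi \cite{CGR}. For $\nu=0$ it goes back to Elliott and Garcke \cite{EG}.

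For constant mobility and smooth potentials, the Mullins-Sekerka limit was derived formally by Pego \cite{Pe}. It was justified by Alikakos, Bates and Chen \cite{ABC} for data close to a high order asymptotic expansion, and by Chen \cite{Ch} in a varifold sense. Kroemer and Laux \cite{KL1} treated a mobility vanishing in one phase, assuming convergence of the energies. For a mobility vanishing at both pure phases, Cahn, Elliott and Novick-Cohen \cite{CEN} formally obtained surface diffusion at very low temperature. Formal limits with both surface and bulk terms were found for polynomial potentials in \cite{DD,LMS}. We know of no previous proof that (S) is the limit of (P), either for $\alpha=0$ or for $\alpha>0$.

Our proof has three main ingredients.

The first concerns the degeneracy. A thin film on which $|u|$ is very close to $1$ would block the bulk flux. When $\beta$ is small such a film costs almost no energy, so the energy estimate cannot exclude it. We exclude it by testing \eqref{CH2} with a truncation of the Laplacian of the solution. An isoperimetric iteration then confines the degeneracy to a set of measure $o(\eps^5)$.

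The second is a weak formulation of (S) which contains neither the curvature nor its surface gradient. The surface flux is identified by means of skew-symmetric test matrices.

The third is a weak-strong uniqueness theorem for this formulation. We use the relative energy of Fischer, Laux and Simon \cite{FLS}. As observed in \cite{AFLM}, that method does not apply directly to Cahn-Hilliard dynamics. In our setting the obstruction is the kink of $h$ along $\Gamma$. We move the kink onto a mollified graph that follows the weak interface, borrowing an idea that Fischer and Hensel \cite{FH} introduced for two-phase fluids. For $\alpha=0$, weak-strong uniqueness was obtained in \cite{FHLS} for a different class of varifold solutions, and for planar surface diffusion in \cite{KL2}. We do not use those results.

Section~\ref{sec:not} contains the definitions and the statements. The estimates for (P) are derived in Section~\ref{sec:apriori} and are used in Section~\ref{sec:limit} to pass to the limit. Uniqueness and the convergence theorem are proved in Section~\ref{sec:uniq}.

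\section{Notation and main results}\label{sec:not}

We write $\|\cdot\|_q$ for the norm of $L^q(\Omega)$ and $\|\cdot\|=\|\cdot\|_2$. The symbol $|\cdot|$ also denotes volume or surface area. For a matrix field $A$ we set $(\dive A)_i=\sum_j\partial_jA_{ij}$. The letters $c,C$ stand for positive constants independent of $\eps$ and $t$. As in \cite{SP}, we use the variable
\[
 z=\phi(u):=\int_0^ua^{1/2},
\]
so that $z=u$ if $\nu=0$ and $z=\arcsin u$ if $\nu=1$. We also set
\[
 \rho=(1-u^2)^{1/2},\qquad r=\phi(1)-|z| .
\]
Then $r$ is comparable to $\rho^{2-\nu}$, $\nabla u=\rho^\nu\nabla z$, and \eqref{CH2} becomes
\begin{equation}\label{CHz}
 \mu=-\eps\rho^{-\nu}\Delta z+\eps^{-1}W'(u).
\end{equation}
The energy and the dissipation are
\[
 E_\eps(u)=\io\Big(\frac\eps2|\nabla z|^2+\frac1\eps W(u)\Big),\qquad
 D_\eps=\io M(u)|\nabla\mu|^2 .
\]

\begin{defi}\label{def:P}
A weak solution to {\rm(P)} is a function $u:Q\to[-1,1]$ with the following properties.
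\begin{itemize}
\item[\rm(i)] $u\in H^1(0,T;H^1(\Omega)')$, $z\in L^\infty(0,T;H^1(\Omega))\cap L^2(0,T;H^2(\Omega))$, $\dn z=0$ and $u(0)=u^0_\eps$.
\item[\rm(ii)] For a.e.\ $t$, the function $\mu$ defined on $\{|u|<1\}$ by \eqref{CHz} satisfies $k(u)\mu\in H^1(\Omega)$ for all $k\in C^1_c(-1,1)$. On $\{|u|=1\}$ we set $\mu=0$ and $\nabla\mu=0$.
\item[\rm(iii)] Equation \eqref{CH1}, with the no-flux condition, holds in $H^1(\Omega)'$ for a.e.\ $t$.
\item[\rm(iv)] $E_\eps(u(t))+\int_0^tD_\eps\le E_\eps(u^0_\eps)$ for a.e.\ $t$.
\end{itemize}
\end{defi}

\begin{osse}
This class contains the solutions constructed in \cite[Theorem~1]{EG} for $\nu=0$ and in \cite[Theorem~1.1]{CGR} for $\nu=1$, $n=3$. They exist for every datum of finite energy with mean value in $(-1,1)$. In those papers the flux is defined by an integral identity. It says that $\rho^{2-\nu}\Delta z\in W^{1,3/2}(\Omega)$ for a.e.\ $t$ and that the flux equals $M\nabla\mu$ where $|u|<1$. Since $\nabla u\in L^6(\Omega)$, (ii) follows from Sobolev's embedding. Property (iv) is part of the statement in \cite{CGR}. In \cite{EG} it holds for the approximate solutions and is preserved by lower semicontinuity. In both cases $\dn z=0$ is inherited from the approximations. Our proofs use nothing beyond Definition~\ref{def:P}.
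\end{osse}

\begin{defi}
A classical solution to {\rm(S)} is a smooth family of nonempty smooth open sets $\Omega^+(t)\Subset\Omega$, $t\in[0,T]$, together with a continuous function $h$, smooth up to $\Gamma(t)=\partial\Omega^+(t)$ from both sides, such that \eqref{S1}-\eqref{S2} hold.
\end{defi}

The sets $\Omega^+(t)$ need not be connected. We denote by $d$ the signed distance from $\Gamma$, positive in $\Omega^+$, and we put $\bar\chi=\sign d$ and $N=\nabla d$. Our sign conventions on $\Gamma$ are
\[
 V=\partial_td,\qquad H=-\Delta d,\qquad [\partial_Nh]=N\cdot(\nabla h^+-\nabla h^-),
\]
where $h^\pm$ is the restriction of $h$ to $\{\pm d>0\}$. The main result is the following.

\begin{teor}\label{teo:main}
Let $n\in\{2,3\}$ and $\nu\in\{0,1\}$, and assume \eqref{regime}. Let a classical solution to {\rm(S)} be given on $[0,T]$, and suppose that
\begin{equation}\label{data}
 u^0_\eps\to u_*\bar\chi(0)\ \text{ in }L^1(\Omega),\qquad E_\eps(u^0_\eps)\to2\sigma|\Gamma(0)|.
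\end{equation}
Then, for any choice of weak solutions $u_\eps$ to {\rm(P)},
\[
 u_\eps\to u_*\bar\chi\ \text{ in }C([0,T];L^1(\Omega)),\qquad
 E_\eps(u_\eps)\to2\sigma|\Gamma|\ \text{ in }L^1(0,T).
\]
\end{teor}

The proof goes through a weak form of (S). Let $\MM$ be a finite measure on $\overline\Omega$ with values in the positive semidefinite symmetric matrices of order $2n+1$. Let $q(x;w,p,g)$ be a quadratic form in the variables $(w,p,g)\in\RR\times\RR^n\times\RR^n$, with bounded Borel coefficients. We denote by $\av q$ the integral of its coefficient matrix against $\MM$. Pointwise inequalities between forms are preserved by $\av\cdot$, and the Cauchy-Schwarz inequality holds. We set
\[
 \TT=\TT(w,p)=p\otimes p-\tfrac12(w^2+|p|^2)\,\mathrm{Id}.
\]

\begin{defi}\label{def:S}
A weak solution to {\rm(S)} with initial energy $E_0$ consists of
\[
 \chi\in C([0,T];L^1(\Omega;\{\pm1\})),\qquad \mu\in L^2(0,T;H^1(\Omega)),
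\]
and a weakly measurable family $\MM_t$ of measures as above, such that for a.e.\ $t$
\begin{align}
 &\av{wp\cdot b}=-\sigma\io\chi\dive b,\label{Wa}\\
 &u_*\ddt\io\chi\varphi=-\io\nabla\mu\cdot\nabla\varphi-\sqrt\alpha\,\av{wg\cdot\nabla\varphi},\label{Wb}\\
 &\av{\TT:\nabla b}=-u_*\io\chi\dive(\mu b),\label{Wc}\\
 &\av{\varphi\,g\cdot p}=0,\qquad
  \av{g\cdot Ap}=-\sqrt\alpha\,\sigma\io\chi\,\dive A\cdot\nabla\mu,\label{Wd}\\
 &\tfrac12\av{w^2+|p|^2}\le E^*(t):=E_0-\int_0^t\big(\|\nabla\mu\|^2+\av{|g|^2}\big).\label{We}
\end{align}
Here $\varphi\in C^1(\overline\Omega)$, $b\in C^1_c(\Omega;\RR^n)$ and the skew-symmetric $A\in C^1_c(\Omega;\RR^{n\times n})$ are arbitrary, and $t\mapsto\io\chi\varphi$ is required to be absolutely continuous.
\end{defi}

A classical solution is a weak one. In that case $\mu=h$, and $\MM_t$ is $2\sigma$ times the area measure on $\Gamma(t)$ times the tensor square of $(1,N,\sqrt\alpha\nabla_\Gamma h)$. Relation \eqref{Wc} is then the Gibbs-Thomson law, and \eqref{Wd} identifies the surface flux.

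\begin{teor}\label{teo:comp}
Assume \eqref{regime}. Let $u_\eps$ be weak solutions to {\rm(P)} such that $E_\eps(u^0_\eps)\to E_0<\infty$ and the mean values of $u^0_\eps$ converge to a point of $(-u_*,u_*)$. Then, for any $T>0$, a subsequence of $u_\eps$ converges in $C([0,T];L^1(\Omega))$ to $u_*\chi$, where $(\chi,\mu,\MM)$ is a weak solution to {\rm(S)} with initial energy $E_0$.
\end{teor}

\begin{teor}\label{teo:uniq}
Let a weak and a classical solution to {\rm(S)} be given on $[0,T]$, with $\chi(0)=\bar\chi(0)$ and $E_0=2\sigma|\Gamma(0)|$. Then $\chi=\bar\chi$ and $E^*=2\sigma|\Gamma|$ on $[0,T]$.
\end{teor}

\begin{osse}
If $\alpha>0$, then $\theta_*=0$, $u_*=1$, and \eqref{S2} reads
\[
 V=\tfrac12[\partial_Nh]+\alpha\sigma^2\Delta_\Gamma H .
\]
Here $\sigma=1$ for $\nu=1$ and $\sigma=\pi/4$ for $\nu=0$. The latter value gives the coefficient $\pi^2/16$ predicted in \cite{CEN}. Data satisfying \eqref{data} are provided by the usual recovery sequences for $E_\eps$. We take the classical solution as given; for its local existence when $\alpha=0$ see \cite{ES}.
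\end{osse}

\begin{osse}
We obtain no rate of convergence in $\eps$, and in Theorem~\ref{teo:main} the interface does not touch $\partial\Omega$. The range $\beta\ll\eps$, where bulk diffusion is formally negligible, is not treated. The restriction $n\le3$ is used in Lemmas~\ref{lem:B} and~\ref{lem:f}.
\end{osse}

\section{A priori estimates}\label{sec:apriori}

In this section and the next we work under the assumptions of Theorem~\ref{teo:comp}, with $\eps$ small. We mostly omit the index $\eps$. We put
\[
 m=\eps\mu,\qquad L=|\log\eps|,
\]
and write $X\lesssim Y$ for $X\le CL^CY$. Integrals containing $\mu$, $1/r$ or $1/\rho$ are taken over $\{|u|<1\}$. On the complement of this set, $\nabla z$ and $D^2z$ vanish a.e. Passing to a subsequence, we may suppose that one of the following holds for all $\eps$:
\[
 \beta\ge\eps^{1/2}\quad\text{(\emph{warm} case)},\qquad\qquad
 \beta<\eps^{1/2}\quad\text{(\emph{cold} case)}.
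\]

\runin{Properties of the potential.}%
We have $W'=\theta\artanh u-u$ and $W''=\theta/\rho^2-1$. In particular $\beta\le\theta$ and $\beta=\cosh^{-2}(u_\theta/\theta)$. By \eqref{regime} it follows that $\theta\ge c/L$, and that $\theta\le C/L$ in the cold case.

Regard $W$ as a function of $x=\rho^2$. Expanding $\artanh$ in a power series, we find
\[
 \frac{\mathrm d^2W}{\mathrm dx^2}=\frac\theta2\sum_{k\ge1}\frac k{2k+1}(1-x)^{k-1}\in\Big[\frac\theta{6x},\frac\theta{4x}\Big].
\]
We integrate from $x=\beta$. With $\lambda(M)=M\log M-M+1$, the result is
\begin{equation}\label{Wprop}
 \frac{\theta\beta}6\lambda(M)\le W\le\frac{\theta\beta}4\lambda(M),\qquad
 \frac\theta3|u|\,|\log M|\le|W'|\le\frac\theta2|\log M|,
\end{equation}
and $uW'$ has the sign of $1-M$ for $u\neq 0$. We also have
\[
 W(1)\le\beta,\qquad |W'|\le C/\rho,\qquad |W-W(1)|\le C\rho^2\log(e/\rho^2).
\]

\runin{Energy estimate.}%
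By (iv), lower semicontinuity and \eqref{Wprop},
\begin{equation}\label{en}
 \sup_tE_\eps(u)+\int_0^TD_\eps\le C,\qquad
 \io\lambda(M)\le\frac{C\eps}{\theta\beta}\le CL .
\end{equation}
We call a time \emph{regular} if $D_\eps\le L^2$ and the properties in (i)-(ii) hold at that time. The other times form a set of measure at most $C/L^2$. All the terms $o(1)$ below are uniform with respect to the times considered.

Let $\psi_\eps(u)=\int_0^u(2aW)^{1/2}$, so that $\io|\nabla\psi_\eps(u)|\le E_\eps(u)$. The functions $\psi_\eps$ converge uniformly on $[-1,1]$ to a strictly increasing function, and $\io W\le C\eps$. Hence, for any times $t_\eps$, a subsequence of $u_\eps(t_\eps)$ converges in $L^1(\Omega)$ to a function with values $\pm u_*$. By conservation of mass this function is not constant. Arguing by contradiction, we see that for every small $\eps$ and every $t$ there is a field $b_0\in C^1_c(\Omega;\RR^n)$ with
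\begin{equation}\label{b0}
 \|b_0\|_{C^1}\le C,\qquad \io b_0\cdot\nabla u\ge1 .
\end{equation}

\runin{Estimate of $z$.}%
We claim that, at regular times,
\begin{equation}\label{H2}
 \|D^2z\|^2+\io\frac{|\nabla z|^4}{r^2}\le C\eps^{-3},\qquad
 \io\frac{|\nabla u|^2}{\rho^2}\lesssim\eps^{-1}.
\end{equation}
The argument is of a known type (compare \cite{JM,CM,CGR}), but we need the dependence on $\eps$. For $0<\kappa<\pi/(2\phi(1))$, integrating $\dive(\tan(\kappa z)|\nabla z|^2\nabla z)$ gives
\begin{equation}\label{bernis}
 \io\frac{\kappa|\nabla z|^4}{\cos^2(\kappa z)}
 +\io\tan(\kappa z)\big(|\nabla z|^2\Delta z+2\nabla z\cdot D^2z\nabla z\big)=0 .
\end{equation}
Using Young's inequality and letting $\kappa$ increase, we get
\[
 \io\frac{|\nabla z|^4}{r^2}\le C\|D^2z\|^2 ,
\]
and \eqref{bernis} holds for $\kappa=\pi/(2\phi(1))$ as well.

Let $k_\delta$ be the piecewise linear function of $r$ which is $0$ for $r\le\delta$ and $1$ for $r\ge2\delta$. Then $|\nabla k_\delta|\le2\cdot\one_{\{\delta<r<2\delta\}}|\nabla z|/r$. We insert \eqref{CHz} in $\io k_\delta\nabla u\cdot\nabla\mu$ and integrate by parts the term containing $\Delta z$. The contribution of $\nabla k_\delta$ vanishes as $\delta\searrow0$, because $|\Delta z||\nabla z|^2/r\in L^1(\Omega)$. Thus
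\[
 \eps\,\mathcal I+\frac1\eps\io\Big(\frac\theta{\rho^2}-1\Big)|\nabla u|^2
 \le\io|\nabla u||\nabla\mu|\le\frac\theta{2\eps}\io\frac{|\nabla u|^2}{\rho^2}+\frac{\eps\beta}{2\theta}D_\eps,
\]
where $\mathcal I=\io\big(|\Delta z|^2-\nu\tan z\,|\nabla z|^2\Delta z\big)$. By \eqref{en},
\begin{equation}\label{I}
 \mathcal I+\frac\theta{2\eps^2}\io\frac{|\nabla u|^2}{\rho^2}\le C\eps^{-3}.
\end{equation}
If $\nu=0$, \eqref{H2} follows by elliptic regularity. If $\nu=1$, we set $Y=\tan z\,\nabla z\otimes\nabla z$ and $X=D^2z+Y$. Identity \eqref{bernis} with $\kappa=1$ can be written in either of the forms
\begin{align*}
 \mathcal I&=\io\big(|\Delta z|^2-|D^2z|^2\big)+\io\big(|X|^2+|\nabla z|^4\big),\\
 2\io|Y|^2&=\io\big(|\nabla z|^4+\tr Y\tr X+2Y:X\big).
\end{align*}
The second gives $\|D^2z\|^2\le C\io(|X|^2+|\nabla z|^4)$. Since $\dn z=0$, we have $\io(|D^2z|^2-|\Delta z|^2)\le C\int_{\partial\Omega}|\nabla z|^2$ (see \cite[Chapter~3]{Gr}). A trace inequality then yields $\|D^2z\|^2\le C\mathcal I+C\|\nabla z\|^2$, and \eqref{H2} again follows from \eqref{I}.

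Finally, we introduce
\[
 w_\eps=(2W/\eps)^{1/2},\qquad p_\eps=\eps^{1/2}\nabla z,\qquad \TT_\eps=\TT(w_\eps,p_\eps).
\]
At regular times $\TT_\eps\in L^2(\Omega)$, and \eqref{CHz} gives
\begin{equation}\label{stress}
 \dive\TT_\eps=-\mu\nabla u .
\end{equation}

\runin{Estimate near the pure phases.}%
From now on, and until the end of the section, we fix a regular time. Let $r_1$ be the value of $r$ at which $M=1/2$; it is comparable to $\beta^{1-\nu/2}$. With $\tau_j=1+j/8$, we define the decreasing sets
\[
 B_j=\{r<r_1/\tau_j\}\cup\{|m|>\tau_j\theta/20\},\qquad j=0,\dots,8 .
\]
For $j\le7$ let $\omega_j=\kappa_j(r)\Psi_j(m)\in H^1(\Omega)$, where the cutoffs are piecewise linear and
\begin{align*}
 &\kappa_j=1\ \text{ for }r\ge r_1/\tau_{j+1/2}, &&\kappa_j=0\ \text{ for }r\le r_1/\tau_{j+1},\\
 &\Psi_j=1\ \text{ for }|m|\le\tau_j\theta/20, &&\Psi_j=0\ \text{ for }|m|\ge\tau_{j+1}\theta/20 .
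\end{align*}
Thus $\omega_j=1$ outside $B_j$ and $\omega_j=0$ on $B_{j+1}$. Moreover $M\ge c$ wherever $\kappa_j>0$.

\begin{lemm}\label{lem:wall}
For $j\le7$,
\[
 \|\nabla\omega_j\|_1\lesssim\eps|B_j|^{1/2},\qquad
 \io\Psi_j(1-\kappa_j)|\nabla u|\lesssim\beta^{1/4}.
\]
\end{lemm}

\begin{proof}
Put $r'=r_1/\tau_j$. By symmetry it is enough to work in $O=\{u>0,\ 0<r<r'\}\subset B_j$. In this set $\rho^2\le\beta/2\le\theta/2$. Hence $W''\ge\theta/(2\rho^2)$, and $W'\ge\theta/7$ by \eqref{Wprop}. Let
\[
 S:=\eps^2\Delta r=\rho^\nu(m-W'(u)).
\]
We have $\nabla u=-\rho^\nu\nabla r$ and $\nabla\rho\cdot\nabla r\ge0$ in $O$. Therefore, where $S\ge0$,
\begin{align}
 \nabla r\cdot\nabla S&=\rho^\nu\nabla r\cdot\nabla m+\rho^{2\nu}W''|\nabla r|^2+\nu\frac S\rho\nabla\rho\cdot\nabla r\nonumber\\
 &\ge-\frac{|\nabla m|^2}{4W''}\ge-\frac{\rho^2|\nabla m|^2}{2\theta}.\label{kato}
\end{align}
Let $\zeta=(1-r/r')^+$. For $\eta>0$, let $H_\eta(S)$ be $1$ for $S\le0$, $0$ for $S\ge\eta$, and affine in between. We multiply $S=\eps^2\Delta r$ by $\one_O\,\zeta k_\delta H_\eta(S)\in H^1(\Omega)$ and integrate by parts:
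\[
 \int_OS\zeta k_\delta H_\eta=\frac{\eps^2}{r'}\int_Ok_\delta H_\eta|\nabla r|^2
 +\frac{\eps^2}\eta\int_{O\cap\{0<S<\eta\}}\!\!\zeta k_\delta\nabla r\cdot\nabla S
 -\eps^2\int_O\zeta H_\eta\nabla r\cdot\nabla k_\delta .
\]
The last term vanishes as $\delta\searrow0$, since $|\nabla z|^2/r\in L^1(\Omega)$. Using \eqref{kato} and $\|\rho\nabla m\|^2=\eps^2\beta D_\eps$, we obtain
\[
 \int_O\zeta S^-+\frac{\eps^2}{r'}\int_{O\cap\{S\le0\}}|\nabla r|^2
 \le\eta|B_j|+\frac{\eps^4\beta D_\eps}{2\theta\eta}.
\]
After optimizing in $\eta$, the right hand side is $\lesssim\eps^2(\beta|B_j|)^{1/2}$.

On $O_1=O\cap\{|m|\le\theta/10\}$ we have $S\le-\theta\rho^\nu/25$. On $O_2=O_1\cap\{0<\kappa_j<1\}$ we have in addition $\zeta\ge c$ and $\rho^2\ge c\beta$. Consequently
\[
 \int_{O_1}|\nabla r|^2\lesssim r_1(\beta|B_j|)^{1/2},\qquad
 |O_2|\lesssim\eps^2\beta^{-\nu/2}(\beta|B_j|)^{1/2}.
\]
The first bound implies the second assertion of the lemma. The two bounds together give
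\[
 \int_O\Psi_j|\nabla\kappa_j|\le\frac C{r_1}|O_2|^{1/2}\Big(\int_{O_1}|\nabla r|^2\Big)^{1/2}
 \lesssim\eps|B_j|^{1/2}\Big(\frac{\beta^{1-\nu/2}}{r_1}\Big)^{1/2}\le C\eps|B_j|^{1/2}.
\]
It remains to note that $\|\kappa_j\nabla\Psi_j\|_1\le C\theta^{-1}\eps(D_\eps|B_j|)^{1/2}$.
\end{proof}

\begin{lemm}\label{lem:B}
The set $B:=B_7$ satisfies $|B|\le\eps^{5.1}$.
\end{lemm}

\begin{proof}
We first show that $\io\omega_j\ge c$ for $j\le7$.

In the warm case $\io\lambda(M)\to0$ by \eqref{en}. So, outside a set of measure $o(1)$, we have $|\log M|\le1/20$. There $|W'|\le\theta/40$ and
\[
 |m-W'|\le2\beta^{-1/2}\eps^2|\Delta z| .
\]
By \eqref{H2} the right hand side has $L^2$ norm at most $C\eps^{1/4}=o(\theta)$. Hence $|B_0|\to0$, which is enough.

In the cold case let $\TT'=\eps\TT_\eps+W(1)\,\mathrm{Id}$. Then $|\TT'|\le C\eps^2|\nabla z|^2+|W-W(1)|$. By \eqref{en} and \eqref{H2},
\[
 \|\TT'\|_1\le C(\eps+\beta),\qquad \|\TT'/\rho\|\le C .
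\]
The function $\Phi(m)=(1-\Psi_j(m))/m$ satisfies $|\Phi|\le C/\theta$ and $|\Phi'|\le C/\theta^2$. We test $\dive\TT'=-m\nabla u$ with $k_\delta\Phi(m)b_0$. The term containing $\nabla k_\delta$ vanishes as $\delta\searrow0$, because $|\TT'||\nabla z|/r$ is integrable by \eqref{H2}. Therefore
\[
 \Big|\io(1-\Psi_j)\,b_0\cdot\nabla u\Big|\lesssim\|\TT'\|_1+\|\TT'/\rho\|\,\|\rho\nabla m\|\lesssim\eps^{1/2}.
\]
Together with \eqref{b0} and the second bound of Lemma~\ref{lem:wall}, this gives
\[
 \frac12\le\io\omega_jb_0\cdot\nabla u=-\io u\dive(\omega_jb_0)\le C\io\omega_j+C\|\nabla\omega_j\|_1 .
\]
The last term tends to zero by Lemma~\ref{lem:wall}, so $\io\omega_j\ge c$ in this case too.

Now $\omega_j$ vanishes on $B_{j+1}$, and $W^{1,1}(\Omega)\subset L^{3/2}(\Omega)$. The Sobolev-Poincar\'e inequality and Lemma~\ref{lem:wall} thus yield
\[
 |B_{j+1}|^{2/3}\le C\|\nabla\omega_j\|_1\lesssim\eps|B_j|^{1/2}.
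\]
By induction $|B_j|\lesssim\eps^{x_j}$ with $x_j=6(1-(3/4)^j)$, and $x_7>5.19$.
\end{proof}

\runin{Estimate of the chemical potential.}%
We set $\omega=\omega_7$ and $\mu^\sharp=\omega\mu\in H^1(\Omega)$, so that $\mu^\sharp=\mu$ outside $B$. Since $|\mu|\le1/\eps$ where $\omega>0$, the two lemmas give
\begin{equation}\label{sharp1}
 \|\nabla\mu^\sharp-\omega\nabla\mu\|_1\lesssim|B|^{1/2}=o(1),\qquad
 \|\omega\nabla\mu\|^2\le CD_\eps .
\end{equation}
By \eqref{H2} we have $\|\nabla z\|_4\le C\eps^{-3/4}$. Hence \eqref{CHz} and Lemma~\ref{lem:B} imply
\[
 \int_B|\mu||\nabla u|\le\eps\|\Delta z\|\,\|\nabla z\|_4|B|^{1/4}+\frac C\eps\Big\|\frac{\nabla u}\rho\Big\|\,|B|^{1/2}
 \lesssim\eps^{-5/4}|B|^{1/4}=o(1).
\]
It then follows from \eqref{stress} that, for $b\in C^1_c(\Omega;\RR^n)$,
\begin{equation}\label{GT}
 \io\TT_\eps:\nabla b=-\io u\dive(\mu^\sharp b)+o(1)\|b\|_\infty .
\end{equation}
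As in \cite{Ch}, the choice $b=b_0$ bounds the mean value of $\mu^\sharp$ by $C(1+\|\nabla\mu^\sharp\|_1)$. We conclude that
\begin{equation}\label{sharp2}
 \|\mu^\sharp\|_{3/2}\le C(1+D_\eps^{1/2}).
\end{equation}

\runin{Estimate of the mobility.}%
We define the interfacial region by $I=\emptyset$ in the warm case, and by
\[
 I=\{\rho^2\ge\delta_\eps\},\qquad \delta_\eps=e^{-\sqrt L},
\]
in the cold case. In the latter case $\theta\log(1/\delta_\eps)\to0$ and $\beta/\delta_\eps\to0$. Since $2W=\rho^2+O(\theta\rho^2\log(e/\rho^2))+O(\beta)$, we get at all times
\begin{equation}\label{onI}
 2W=(1+o(1))\rho^2\ \text{ on }I,\qquad |I|\le C\eps/\delta_\eps=o(1),\qquad \int_IM\le C .
\end{equation}

\begin{lemm}\label{lem:M}
At regular times, $M_b:=M\one_{\Omega\setminus I}$ satisfies $\|M_b-1\|_1=o(1)$.
\end{lemm}

\begin{proof}
In the warm case this follows from \eqref{en}. In the cold case $u_\theta>1/2$. Let $\zeta$ be an odd Lipschitz function, equal to $-2u$ on $[0,1/2]$, nondecreasing on $[1/2,1]$, with $\zeta(u_\theta)=0$ and $|\zeta|\le1$. Then $\zeta W'\ge0$ and
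\[
 -\eps^2\io\zeta(u)\Delta z\ge-2\eps^2\|\nabla z\|^2\ge-C\eps .
\]
Outside $B$ we have $-\eps^2\Delta z=\rho^\nu(\eps\mu^\sharp-W')$. Therefore
\[
 \int_{\Omega\setminus B}\rho^\nu\zeta W'\le C\eps+\eps\|\mu^\sharp\|_1+\eps^2\|\Delta z\|\,|B|^{1/2}\lesssim\eps .
\]
Letting $\zeta$ tend to $\sign(u-u_\theta)$ on $(1/2,1]$, we obtain $\int_{\Omega\setminus(B\cup I)}\rho^\nu|W'|\lesssim\eps$. On $\Omega\setminus(B\cup I)$ we have $M\ge c$, so \eqref{Wprop} gives
\[
 |M-1|\le CM|\log M|\le\frac{C\delta_\eps^{1/2}}{\theta\beta}\rho^\nu|W'| .
\]
Hence $\|M_b-1\|_1\lesssim|I|+|B|/\beta+\delta_\eps^{1/2}\eps/\beta$. Each of these terms decays faster than any power of $1/L$.
\end{proof}

\section{Existence of weak solutions to the limit problem}\label{sec:limit}

This section is devoted to the proof of Theorem~\ref{teo:comp}. All limits are taken along subsequences. At non-regular times we put $\omega=\mu_\eps^\sharp=0$.

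\runin{Compactness.}%
By \eqref{en}, $\io M\le CL$ at all times, and the non-regular times have measure at most $C/L^2$. Lemma~\ref{lem:M} and \eqref{onI} then give
\begin{equation}\label{Mlim}
 M_b\to1\ \text{ in }L^1(Q),\qquad \int_{t_1}^{t_2}\!\io M\le C(t_2-t_1)+o(1).
\end{equation}
Thus the flux $M\nabla\mu_\eps$ is bounded in $L^1(Q)$. Moreover, for $\varphi\in C^1(\overline\Omega)$,
\[
 \Big|\io(u_\eps(t_2)-u_\eps(t_1))\varphi\Big|\le C\|\nabla\varphi\|_\infty\big(t_2-t_1+o(1)\big)^{1/2}.
\]
We combine this with the compactness in space noted before \eqref{b0}. The Ascoli argument gives $u_\eps\to u_*\chi$ in $C([0,T];L^1(\Omega))$, with $\chi=\pm1$.

By \eqref{sharp1} and \eqref{sharp2} there is $\mu\in L^2(0,T;H^1(\Omega))$ such that
\begin{equation}\label{mulim}
 \begin{gathered}
 \mu_\eps^\sharp\rightharpoonup\mu\ \text{ in }L^{3/2}(Q),\qquad
 \omega\nabla\mu_\eps\rightharpoonup\nabla\mu\ \text{ in }L^2(Q),\\
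 \nabla\mu^\sharp_\eps-\omega\nabla\mu_\eps\to0\ \text{ in }L^1(Q).
 \end{gathered}
\end{equation}
The sequence $M_b^{1/2}\nabla\mu_\eps$ is bounded in $L^2(Q)$. It coincides with $M_b^{1/2}\omega\nabla\mu_\eps$ outside a set of vanishing measure, and $M_b^{1/2}\to1$ in $L^2(Q)$. Hence
\begin{equation}\label{bulk}
 M_b^{1/2}\nabla\mu_\eps\rightharpoonup\nabla\mu\ \text{ in }L^2(Q),\qquad
 M_b\nabla\mu_\eps\rightharpoonup\nabla\mu\ \text{ in }L^1(Q).
\end{equation}

Let $g_\eps=\one_IM^{1/2}\nabla\mu_\eps$. The vector $(w_\eps,p_\eps,g_\eps)$ is bounded in $L^2(Q)$. Its tensor square therefore converges weakly to a positive semidefinite matrix measure on $\overline Q$. Since $(w_\eps,p_\eps)$ is bounded in $L^\infty(0,T;L^2(\Omega))$, all entries of this measure, except possibly those of the block $g\otimes g$, are absolutely continuous with respect to time. We discard the singular part, which can only help in \eqref{We}, and write the rest as $\MM_t\,\mathrm dt$. It is enough to verify \eqref{Wa}-\eqref{We} in time-integrated form.

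\runin{Relations \eqref{Wa}-\eqref{Wc} and \eqref{We}.}%
We have $w_\eps p_\eps=\nabla\psi_\eps(u_\eps)$ and $\psi_\eps(u_\eps)\to\sigma\chi$. This gives \eqref{Wa}. By \eqref{onI},
\[
 M\nabla\mu_\eps=M_b\nabla\mu_\eps+(\eps/\beta)^{1/2}(1+o(1))\,w_\eps g_\eps,
\]
so \eqref{Wb} follows from \eqref{bulk}. Relation \eqref{Wc} follows from \eqref{GT} and \eqref{mulim}. Here the non-regular times are negligible because $\|\TT_\eps\|_1\le C$. Finally, $D_\eps=\|M_b^{1/2}\nabla\mu_\eps\|^2+\|g_\eps\|^2$. Integrating (iv) against a nonnegative function of time and using lower semicontinuity, we obtain \eqref{We}.

\runin{Relations \eqref{Wd}.}%
In the warm case $\alpha=0$ and $g_\eps=0$, so there is nothing to prove. In the cold case let $\hat\psi_\eps(u)=\int_0^u\rho^{1-\nu}\one_{\{\rho^2\ge\delta_\eps\}}$. Then $\hat\psi_\eps(u_\eps)\to\sigma\chi$ and
\begin{equation}\label{gp}
 g_\eps\otimes p_\eps=(\eps/\beta)^{1/2}\,\nabla\mu_\eps\otimes\nabla\hat\psi_\eps(u_\eps).
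\end{equation}
Define $G_\eps$ by $G_\eps(0)=G_\eps'(0)=0$ and $G_\eps''=(\eps/\beta)^{1/2}\hat\psi'_\eps/M$. Since $|G_\eps''|\le(\eps\beta)^{1/2}/\delta_\eps$, we have $G_\eps\to0$ in $W^{2,\infty}(-1,1)$. Testing \eqref{CH1} with $\varphi G_\eps'(u_\eps)$, where $\varphi\in C^1_c((0,T)\times\overline\Omega)$, we get
\[
 \int_Q\varphi\,g_\eps\cdot p_\eps=\int_Q\big(\varphi_tG_\eps(u_\eps)-G_\eps'(u_\eps)M\nabla\mu_\eps\cdot\nabla\varphi\big)\to0 .
\]
This proves the first relation in \eqref{Wd}.

On $I$ we have $\kappa_7=1$ and $M\ge1$. At regular times, it follows that $|\nabla\mu_\eps-\nabla\mu_\eps^\sharp|\le C\one_B|g_\eps|$ on $I$. Hence
\[
 \io|\nabla\mu_\eps-\nabla\mu^\sharp_\eps|\,|\nabla\hat\psi_\eps(u_\eps)|\le CL\|\nabla z\|_4|B|^{1/4}=o(1).
\]
For a skew-symmetric $A$ with compact support we also have
\[
 \io\nabla\mu^\sharp_\eps\cdot A\nabla\hat\psi_\eps(u_\eps)=-\io\hat\psi_\eps(u_\eps)\dive A\cdot\nabla\mu^\sharp_\eps .
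\]
The non-regular times contribute at most $C/L$ to $\int_Q|g_\eps||p_\eps|$. The second relation in \eqref{Wd} now follows from \eqref{gp} and \eqref{mulim}. This proves Theorem~\ref{teo:comp}.\qed

\section{Uniqueness and convergence}\label{sec:uniq}

We now compare a weak and a classical solution to (S). We may assume $u_*=\sigma=1$. To achieve this, one divides $w$ and $p$ by $\sqrt\sigma$, divides $\mu$, $g$ and $h$ by $\sigma/u_*$, multiplies $t$ by $\sigma/u_*^2$, and replaces $\alpha$ and $E_0$ by $\alpha\sigma$ and $E_0/\sigma$. In this section the constants depend only on $\Omega$, $\alpha$, $T$ and the classical solution.

\runin{The relative energy.}%
Fix $R>0$ such that $\{|d|\le4R\}\subset\Omega$ and $d$ is smooth there. Let $\pi$ be the projection onto $\Gamma$, $U=\{|d|<3R\}$ and $\bar d=\min(|d|,R)$. In $U$ we use the coordinates $x=y+sN(y)$, $y\in\Gamma$. We denote the norm of $L^2(\Gamma)$ by $\|\cdot\|_\Gamma$.

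Let $\zeta$ be a smooth even cutoff with $0\le\zeta\le1$, equal to $1$ on $[-2R,2R]$ and supported in $(-3R,3R)$. Let $\xi=\eta(d)N$, where $\eta$ is smooth, even and supported in $[-R,R]$, with $\eta(0)=1$, $0\le\eta\le1$ and $1-\eta(d)^2\ge c\bar d^{\,2}$. We set $v=\chi-\bar\chi$ and
\begin{gather*}
 \exc=\tfrac12(w^2+|p|^2)-w\xi\cdot p=\tfrac12|p-w\xi|^2+\tfrac12(1-|\xi|^2)w^2,\\
 \calE=E^*+\io\chi\dive\xi,\qquad \calV=\io\bar d\,|v|,\qquad \calR=\calE+\calV .
\end{gather*}
The functions $\calE$ and $\calV$ are continuous in time. By \eqref{Wa} and \eqref{We}, $\av\exc\le\calE$ for a.e.\ $t$.

Let $\Theta(y)=\int_{-3R}^{3R}|v|\,\mathrm ds$. Since $|v|\le2$, we have $\Theta^2\le C\int_{-3R}^{3R}|s||v|\,\mathrm ds$. Using also the one-dimensional Sobolev inequality in $s$, we get, for $\varphi\in H^1(\Omega)$,
\begin{equation}\label{vphi}
 \|\Theta\|_\Gamma^2\le C\calV,\qquad
 \io|v|\big(|\varphi|+\bar d\,|\nabla\varphi|\big)\le C\calV^{1/2}\|\varphi\|_{H^1}.
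\end{equation}

\runin{Comparison fluxes.}%
We extend $h^\pm$ smoothly across $\Gamma$ and divide $h^+-h^-$ by $2d$. After a cutoff, this gives the decomposition
\[
 h=h_0+k|d|,
\]
where $h_0$ and $k$ are smooth in $[0,T]\times\overline\Omega$ and $k$ is supported in $\{|d|\le R\}$. On $\Gamma$ we have $h_0=H$, $2k=[\partial_Nh]$ and $V=k+\alpha\Delta_\Gamma H$. Define
\begin{gather*}
 A=\nabla h_0\otimes\xi-\xi\otimes\nabla h_0,\qquad G=\nabla h+kvN,\qquad P=\sqrt\alpha\,Ap,\\
 \calD=\|\nabla\mu-G\|^2+\av{|g-P|^2},\qquad
 \Lambda(\varphi)=\io G\cdot\nabla\varphi-\alpha\io\chi\dive A\cdot\nabla\varphi .
\end{gather*}
Since $A$ is skew-symmetric, \eqref{Wa} gives, for $\varphi\in C^1(\overline\Omega)$,
\begin{equation}\label{skew}
 -\io\chi\dive A\cdot\nabla\varphi=\av{w\nabla\varphi\cdot Ap}.
\end{equation}
On $\Gamma$ we have $AN=\nabla_\Gamma H$, and $\nabla\bar\chi$ is $2N$ times the area measure. Hence
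\[
 -\io\bar\chi\dive A\cdot\nabla\varphi=-2\iga\varphi\,\Delta_\Gamma H .
\]
As $\dive\dive A=0$, this also shows that $\dive A\cdot N=-\Delta_\Gamma H$ on $\Gamma$. Furthermore $\io\nabla h\cdot\nabla\varphi=-2\iga k\varphi$. So the field $b'=-kN+\alpha\dive A$ satisfies $b'\cdot N=-V$ on $\Gamma$, and
\begin{equation}\label{Lam}
 \Lambda(\varphi)=-2\iga V\varphi-\io v\,b'\cdot\nabla\varphi\qquad\text{for all }\varphi\in H^1(\Omega).
\end{equation}
Combining \eqref{Wb}, \eqref{skew} and \eqref{Lam}, we find that, for smooth $\varphi(x,t)$,
\begin{equation}\label{vt}
 \ddt\io v\varphi=\io v(\varphi_t+b'\cdot\nabla\varphi)-\io(\nabla\mu-G)\cdot\nabla\varphi-\sqrt\alpha\,\av{w(g-P)\cdot\nabla\varphi}.
\end{equation}

\runin{The height function.}%
For small $\ell>0$, let $K(y,y')$ be a fixed smooth bump function of $|y-y'|/\ell$, supported in $\{|y-y'|<\ell\}$ and normalized so that $\iga K(y,y')\,\mathrm dy'=1$. We set
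\[
 \chi^\ell(y,s)=\iga K(y,y')\chi(y',s)\,\mathrm dy',\qquad
 f(y)=f_\ell(y)=\frac12\int\big(\chi^\ell(y,s)-\sign s\big)\zeta(s)\,\mathrm ds .
\]
We extend $f$ to $U$ as $f\circ\pi$, and we put
\[
 \tilde d=d+f,\qquad \tilde\chi=\sign\tilde d,\qquad
 \tilde\Theta(y)=\int|\chi-\tilde\chi|\,\zeta\,\mathrm ds .
\]
The next lemma shows that the graph $\{\tilde d=0\}$ approximates the weak interface to second order in $\ell$.

\begin{lemm}\label{lem:f}
There are $c_*,\ell_1\in(0,1)$ with the following property. If $\ell\le\ell_1$, then at a.e.\ time at which $\calR\le c_*\ell^2$ we have $|f|\le R$, $|\nabla f|\le C$, and
\begin{gather}
 \|f\|_\Gamma^2\le C\calV,\qquad
 \|\nabla f\|_\Gamma^2+\av{\one_Uw^2(f^2+|\nabla f|^2)}\le C\calR,\label{f1}\\
 \|\tilde\Theta\|_\Gamma\le C\ell\,\calE^{1/2},\label{f2}\\
 \big\|\sup\nolimits_s|\partial_tf|\big\|_\Gamma\le C\ell^{-1}(\calV+\calD)^{1/2}.\label{f3}
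\end{gather}
\end{lemm}

\begin{proof}
Let $\Gamma_y=\{y'\in\Gamma:|y'-y|<2\ell\}$, $\calC_y=\{x\in U:\pi x\in\Gamma_y\}$ and $\calE_y=\av{\one_{\calC_y}\exc}$. Since $n\le3$, we have $\calR\le c_*\ell^{n-1}$.

Take a cutoff $\varphi=\varphi\circ\pi$ which is $1$ on $\Gamma_y$ and is supported in a ball of radius $3\ell$. From $w^2\le2\exc+2w\xi\cdot p$, $\xi\cdot\nabla\varphi=0$ and \eqref{Wa} we infer
\begin{equation}\label{dens}
 \av{\one_{\calC_y}w^2}\le2\calE-2\io\chi\varphi\dive\xi\le C\ell^{n-1}.
\end{equation}
By \eqref{Wa}, $\chi\in BV(\Omega)$. The tangential part of $wp$ is that of $w(p-w\xi)$, and $-wN\cdot p\le\exc$ in $U$. Thus, in the coordinates $(y,s)$,
\begin{equation}\label{var}
 |\nabla_y\chi|(\calC_y)\le C\big(\ell^{n-1}\calE_y\big)^{1/2},\qquad
 (\partial_s\chi)^-(U)\le C\calE .
\end{equation}

We have $\iga\nabla_yK\,\mathrm dy'=0$ and $|\nabla_yK|\le C\ell^{-n}$. Poincar\'e's inequality and \eqref{var} therefore give the second of the bounds
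\[
 |f(y)|^2\le C\ell^{1-n}\int_{\Gamma_y}\Theta^2,\qquad
 |\nabla f(y)|^2\le C\ell^{1-n}\calE_y,
\]
while the first is immediate. They imply $|f|\le R$, if $c_*$ is small, and $|\nabla f|\le C$. Integrating them by Fubini's theorem, and using \eqref{vphi} and \eqref{dens}, we obtain \eqref{f1}.

We turn to \eqref{f2}. Since $\Gamma$ has dimension at most two, for a.e.\ $s$ the Sobolev-Poincar\'e inequality gives
\[
 \|(\chi-\chi^\ell)(\cdot,s)\|_{L^2(\{|\cdot-y|<\ell\})}\le C\ell^{(3-n)/2}|\nabla_y\chi(\cdot,s)|(\Gamma_y).
\]
We integrate in $s$, apply Minkowski's inequality and \eqref{var}, and sum the squares over a covering of $\Gamma$ with bounded overlap. The result is
\begin{equation}\label{moll}
 \Big\|\int|\chi-\chi^\ell|\,\zeta\,\mathrm ds\Big\|_\Gamma\le C\ell\,\calE^{1/2}.
\end{equation}
Now fix $y$. By \eqref{var}, the negative variation of $\chi^\ell(y,\cdot)$ is at most $C\ell^{1-n}\calE\le1/2$, if $c_*$ is small. Hence there is $s_0\in[-3R,3R]$ such that $\chi^\ell\le0$ for $s<s_0$ and $\chi^\ell\ge-1/2$ for $s>s_0$. Since $|\chi|=1$, it follows that
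\[
 |\chi^\ell-\sign(s-s_0)|\le3(1-|\chi^\ell|)\le3|\chi-\chi^\ell| .
\]
The function $\sign(s+f)-\sign(s-s_0)$ has constant sign. By the definition of $f$, and since $|f|\le R$, it has the same integral against $\zeta$ as $\chi^\ell-\sign(s-s_0)$. Therefore $\tilde\Theta\le7\int|\chi-\chi^\ell|\zeta\,\mathrm ds$, and \eqref{f2} follows from \eqref{moll}.

Finally, we can write $f(x,t)=\io\hat K(x,x',t)v(x',t)\,\mathrm dx'$. The kernel is smooth, is supported in $x'\in\calC_{\pi x}$, and satisfies $|\partial_t\hat K|+|\nabla_{x'}\hat K|\le C\ell^{-n}$. By \eqref{vt} and \eqref{dens}, with $y=\pi x$,
\[
 |\partial_tf(x)|^2\le C\ell^{-n-1}\Big(\int_{\Gamma_y}\Theta^2+\int_{\calC_y}|\nabla\mu-G|^2+\av{\one_{\calC_y}|g-P|^2}\Big).
\]
Integration in $y$ gives \eqref{f3}.
\end{proof}

\begin{lemm}\label{lem:V}
For every $\delta>0$ there are $\ell_0\in(0,\ell_1]$ and $C_\delta$ such that
\[
 \calV\le\delta\calE+C_\delta\|f_{\ell_0}\|_\Gamma^2
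\]
at a.e.\ time at which $\calR\le c_*\ell_0^2$.
\end{lemm}

\begin{proof}
Let $\Theta_0=\int_{-2R}^{2R}|v|\,\mathrm ds$. By \eqref{f2} with $\ell=\ell_0$,
\[
 \|\Theta_0\|_\Gamma\le2\|f_{\ell_0}\|_\Gamma+C\ell_0\calE^{1/2}.
\]
If $\chi(y,\cdot)$ is nondecreasing, then $\int_{-2R}^{2R}|s||v|\,\mathrm ds\le\Theta_0^2$. By \eqref{var}, the remaining points $y$ form a set of measure at most $C\calE$. Hence
\[
 \int_{\{|d|<2R\}}\bar d\,|v|\le C\|\Theta_0\|_\Gamma^2+C\|\Theta_0\|_\Gamma\,\calE^{1/2}.
\]
In $\Omega\cap\{|d|>R\}$ we have $\xi=0$. There the set $\{v\neq0\}$ has relative perimeter at most $C\calE$ and volume at most $C\calV$, which is small. The relative isoperimetric inequality, applied in each component, gives
\[
 \int_{\Omega\cap\{|d|>R\}}|v|\le C\calE^{n/(n-1)}\le C\ell_0\calE .
\]
It remains to use Young's inequality and to take $\ell_0$ small.
\end{proof}

\runin{The relative energy inequality.}%
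Let $\varsigma$ be a smooth even function with $0\le\varsigma(s)\le|s|$, $|\varsigma'|\le2$, and $\varsigma(s)=|s|$ for $|s|\ge\ell^2$. We move the kink of $h$ by setting
\[
 h_1=k\,\varsigma(\tilde d),\qquad \tilde h=h_0+h_1,
\]
and we define
\[
 \calF=E^*-2|\Gamma|-\io h_0v-\io h_1(\chi-\tilde\chi).
\]
Since $\io\bar\chi\dive\xi=-2|\Gamma|$, we have
\[
 \calF-\calE=-\io(h_0+\dive\xi)v-\io h_1(\chi-\tilde\chi).
\]
The function $h_0+\dive\xi$ vanishes on $\Gamma$. Moreover $|h_1|\le C(|d|+|f|)$, $|\chi-\tilde\chi|\le|v|+|\bar\chi-\tilde\chi|$ and $\|f\|_\Gamma\le C\|\Theta\|_\Gamma$. Together with \eqref{vphi}, this gives
\begin{equation}\label{FE}
 |\calF-\calE|\le C_0\calV,
\end{equation}
with $C_0$ independent of $\ell$.

\begin{lemm}\label{lem:F}
If $\ell\le\ell_1$ and $\calR\le c_*\ell^2$ on a time interval, then on this interval $\calF$ is absolutely continuous and
\[
 \calF'+\tfrac14\calD\le C\ell^2 ,
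\]
where $C$ does not depend on $\ell$.
\end{lemm}

\begin{proof}
\emph{Step 1: time derivative.} For fixed $\ell$, the function $\tilde h$ is continuous in time with values in $C^1(\overline\Omega)$. By \eqref{f3}, $\partial_t\tilde h\in L^2(Q)$ on the interval considered. So $\tilde h$ can be used as a time dependent test function in \eqref{Wb}. Since $\varsigma(0)=0$, we have $\ddt\io h_1\tilde\chi=\io\tilde\chi\,\partial_th_1$. Using also $\ddt|\Gamma|=\iga HV$, we find
\begin{align}
 \calF'={}&-\io\nabla\mu\cdot\nabla(\mu-\tilde h)-\av{g\cdot(g-\sqrt\alpha\,w\nabla\tilde h)}\nonumber\\
 &-\io v\,\partial_th_0-\io(\chi-\tilde\chi)\partial_th_1 .\label{F1}
\end{align}
We have $|\partial_th_1|\le C(1+|\partial_tf|)$. By \eqref{f2} and \eqref{f3}, the last term is therefore at most $C\ell(\ell+\calD^{1/2})$ in absolute value.

Let $\tilde P=\sqrt\alpha\,\big(w\nabla\tilde h-(\xi\cdot\nabla\tilde h)p\big)$. By the first relation in \eqref{Wd}, which extends to continuous $\varphi$, the bracket in \eqref{F1} equals $\av{g\cdot(g-\tilde P)}$. We now use the inequality
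\[
 -g\cdot(g-\tilde P)\le-\tfrac12|g-P|^2+\tfrac12|P-\tilde P|^2-P\cdot(g-\tilde P),
\]
together with its analogue for $\nabla\mu$, $\nabla\tilde h$ and $G$. Since $P\cdot p=0$, the second relation in \eqref{Wd} and \eqref{skew} give
\[
 \av{P\cdot(g-\tilde P)}=-\alpha\io\chi\dive A\cdot\nabla(\mu-\tilde h).
\]
Consequently
\begin{align}
 \calF'\le{}&-\tfrac12\calD+\tfrac12\|G-\nabla\tilde h\|^2+\tfrac12\av{|P-\tilde P|^2}\nonumber\\
 &-\Lambda(\mu-\tilde h)-\io v\,\partial_th_0+C\ell(\ell+\calD^{1/2}).\label{F2}
\end{align}

\emph{Step 2: quadratic terms.} A direct computation gives
\[
 G-\nabla\tilde h=\big(|d|-\varsigma(\tilde d)\big)\nabla k+k\big(\chi-\varsigma'(\tilde d)\big)N-k\varsigma'(\tilde d)\nabla f .
\]
Here $|\chi-\varsigma'(\tilde d)|^2\le C|\chi-\tilde\chi|+C\one_{\{|\tilde d|\le\ell^2\}}$. Next, $|\nabla\tilde h|\le C$, and up to an error bounded by $C|p-w\xi|$ the difference $P-\tilde P$ equals
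\[
 -\sqrt\alpha\,w\big[(1-|\xi|^2)\nabla h_0+(\mathrm{Id}-\xi\otimes\xi)\nabla h_1\big].
\]
The expression in square brackets is bounded by $C\bar d+C\one_U(|f|+|\nabla f|)$. Hence \eqref{f1} and \eqref{f2} yield
\begin{equation}\label{quad}
 \|G-\nabla\tilde h\|^2+\av{|P-\tilde P|^2}\le C\ell^2 .
\end{equation}

\emph{Step 3: norm of $\varphi:=\mu-\tilde h$.} By \eqref{quad}, $\|\nabla\varphi\|\le\calD^{1/2}+C\ell$. By \eqref{Wc} and \eqref{Wa},
\[
 \io\chi\dive(\varphi\xi)=\av{\tilde h\,w\xi\cdot p-\TT:\nabla\xi}.
\]
Since $\av{w^2}\le2E^*\le C$, replacing $p$ by $w\xi$ on the right causes an error $O(\calE^{1/2})$. What remains is
\[
 \big\langle w^2\big[\tilde h|\xi|^2+\tfrac12(1+|\xi|^2)\dive\xi-\xi\cdot(\xi\cdot\nabla)\xi\big]\big\rangle .
\]
The expression in square brackets is bounded by $C\bar d+C\one_U|f|$, so this term is $O(\ell)$ by \eqref{f1}. On the other hand $\io\chi\dive\xi=-2|\Gamma|+O(\calV^{1/2})$, which stays away from zero if $\ell_1$ is small. The mean value of $\varphi$ is thus bounded by $C(\ell+\|\nabla\varphi\|)$, and
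\begin{equation}\label{H1}
 \|\varphi\|_{H^1}\le C(\ell+\calD^{1/2}).
\end{equation}

\emph{Step 4: the Gibbs-Thomson law.} Let $b=\zeta(d)\,b'\circ\pi$. Then $|b-b'|\le C\bar d$, and in $\{|d|<2R\}$
\begin{equation}\label{bprop}
 (N\cdot\nabla)b=0,\qquad \partial_td+b\cdot\nabla d=0 .
\end{equation}
We have $2\iga V\varphi=\io\bar\chi\dive(\varphi b)$. So \eqref{Lam} can be rewritten as
\[
 -\Lambda(\varphi)=\io\chi\dive(\varphi b)-\io v\big[(b-b')\cdot\nabla\varphi+\varphi\dive b\big].
\]
By \eqref{vphi} and \eqref{H1}, the last integral is at most $C\ell(\ell+\calD^{1/2})$ in absolute value.

In the first integral we substitute $\varphi=\mu-h_0-h_1$. The function $h_1\tilde\chi$ is Lipschitz with compact support. Hence, by \eqref{f2},
\[
 \io\chi\dive(h_1b)=\io(\chi-\tilde\chi)\dive(h_1b)=O(\ell^2).
\]
Let $\Sigma$ be the symmetric part of $\nabla b$, and let $Z=2\Sigma\xi-\xi\dive b$. By \eqref{bprop}, $\xi\cdot\Sigma\xi=0$. Therefore
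\[
 \TT:\nabla b=(p-w\xi)\cdot\Sigma(p-w\xi)-\exc\dive b+wp\cdot Z .
\]
Then \eqref{Wc} and \eqref{Wa} give $\io\chi\dive(\mu b)=\io\chi\dive Z+O(\calE)$. Collecting these facts in \eqref{F2}, we arrive at
\begin{align}
 \calF'\le{}&-\tfrac12\calD+C\ell(\ell+\calD^{1/2})\nonumber\\
 &+\io\bar\chi\dive(Z-h_0b)+\io v\big[\dive(Z-h_0b)-\partial_th_0\big].\label{F3}
\end{align}

\emph{Step 5: cancellations.} On $\Gamma$ we have $(Z-h_0b)\cdot N=HV-\dive b$, and by \eqref{bprop}
\[
 \iga\dive b=\iga\dive_\Gamma b=\iga HV .
\]
So the first integral in \eqref{F3} vanishes.

Differentiating the second identity in \eqref{bprop} and using the first, we get $2\Sigma N=-(\partial_t+b\cdot\nabla)N$ near $\Gamma$. The divergence of the first identity reads $\sum_{i,j}\partial_jN_i\,\partial_ib_j=-N\cdot\nabla\dive b$. Since $\eta(d)=1+O(d^2)$, it follows that on $\Gamma$
\[
 \dive Z=-(\partial_t+b\cdot\nabla)\Delta d-\Delta d\,\dive b=\partial_th_0+\dive(h_0b).
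\]
In the last equality we used that $h_0=-\Delta d$ on $\Gamma$, and that $\partial_t+b\cdot\nabla$ is tangent to the moving surface. The expression in square brackets in \eqref{F3} is thus bounded by $C\bar d$, and the second integral is at most $C\calV$. Young's inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{teo:uniq}]
Fix $\ell_0$ as in Lemma~\ref{lem:V}, with $\delta=1/(2C_0+2)$. Let $\ell\le\ell_0$, and suppose that $\calR\le c_*\ell^2$ on $[t_1,t_2]$. We put
\[
 \mathcal N=\io\zeta(d)f_{\ell_0}^2,
\]
which is comparable to $\|f_{\ell_0}\|_\Gamma^2$. By \eqref{FE}, \eqref{f1} and Lemma~\ref{lem:V}, there is a constant $C_1$ such that $\calF+C_1\mathcal N$ is bounded above and below by positive multiples of $\calR$. By \eqref{f1} and \eqref{f3} at the fixed scale $\ell_0$,
\[
 C_1\mathcal N'\le C\calV^{1/2}(\calV+\calD)^{1/2}\le\tfrac14\calD+C\ell^2 .
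\]
We add the inequality of Lemma~\ref{lem:F} and integrate. This yields
\[
 \calR(t)\le C_2\big(\calR(t_1)+\ell^2(t-t_1)\big)\qquad\text{for }t\in[t_1,t_2],
\]
where $C_2\ge1$ does not depend on $\ell$, $t_1$ or $t_2$.

Let $t_*=c_*/(4C_2)$. Since $\calR$ is continuous, we deduce that
\[
 \calR(t_1)\le t_*\ell^2\quad\Longrightarrow\quad
 \calR\le\tfrac12c_*\ell^2\ \text{ on }[t_1,t_1+t_*]\cap[0,T].
\]
Here $\ell\in(0,\ell_0]$ is arbitrary, and $t_*$ does not depend on it. After finitely many steps we obtain the stability estimate
\[
 \calR(t)\le C\calR(0)\qquad\text{for all }t\in[0,T],
\]
valid whenever $\calR(0)$ is small enough. Under the assumptions of the theorem $\calR(0)=0$. Hence $\calV=\calE=0$ on $[0,T]$, which is the assertion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{teo:main}]
By \eqref{data}, Theorem~\ref{teo:comp} applies to every subsequence, with $\chi(0)=\bar\chi(0)$ and $E_0=2\sigma|\Gamma(0)|$. By Theorem~\ref{teo:uniq} the limit is always $u_*\bar\chi$. So the whole family converges in $C([0,T];L^1(\Omega))$. Moreover, \eqref{We} gives
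\[
 \limsup_{\eps\searrow0}\int_0^TE_\eps(u_\eps)\le\int_0^T2\sigma|\Gamma| .
\]
On the other hand, for every $t$,
\[
 \liminf_{\eps\searrow0}E_\eps(u_\eps(t))\ge\liminf_{\eps\searrow0}\io|\nabla\psi_\eps(u_\eps(t))|\ge2\sigma|\Gamma(t)| .
\]
These two facts imply the convergence of the energies in $L^1(0,T)$.
\end{proof}

\end{document}
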